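\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\bV}{\mathbf V}
\newcommand{\pl}{\parallel}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Localization on irrational half-spaces]{Localization for periodic Schr\"odinger operators on irrational half-spaces via a monotone Rellich function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a periodic Schr\"odinger operator is restricted to a half-space with irrational normal, surface states fill its spectral gaps. We determine their spectral type in the gap above the first band. For every smooth real periodic potential on $\R^d$, $d\geq2$, every Diophantine normal and every position of the boundary, the Dirichlet operator has simple pure point spectrum in this gap, with uniformly exponentially localized eigenfunctions and exponential dynamical localization. No parameter is assumed to be small or large. All the eigenvalues are values of one Rellich function, which is Lipschitz monotone in the position of the boundary.
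\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq2$, let $\Gamma\subset\R^d$ be a lattice, and let $V\in C^\infty(\R^d;\R)$ be $\Gamma$-periodic. This paper is concerned with the operators
\begin{equation}\label{model}
H(\theta)=-\Delta+V(x)\ \text{ on }L^2(\Omega_\theta),\qquad \Omega_\theta=\{x\in\R^d:\ x\cdot\nu>\theta\},
\end{equation}
with the Dirichlet boundary condition. They describe a perfect crystal cut along a hyperplane. The position $\theta\in\R$ of the cut plays the role of a phase, and the unit normal $\nu$ that of a frequency. We take $\nu$ in
\begin{equation}\label{DC}
{\rm DC}_{\tau,\gamma}=\left\{\nu\in\mathbb S^{d-1}:\ |n\cdot\nu|\geq\gamma|n|^{-\tau}\ \text{ for all }n\in\Gamma\setminus\{0\}\right\}
\end{equation}
for some $\tau,\gamma>0$. Almost every unit vector satisfies such a condition.

Let $\mu_1(k)\leq\mu_2(k)\leq\cdots$ be the band functions of the crystal, that is, the eigenvalues of $H_{\rm per}(k)=(-i\nabla+k)^2+V$ on $L^2(\R^d/\Gamma)$. Our only further assumption is that the first gap is open:
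\begin{itemize}
\item[({\bf G})] the interval $I:=(\max_k\mu_1(k),\ \min_k\mu_2(k))$ is not empty.
\end{itemize}

If the boundary is parallel to a lattice hyperplane, then $H(\theta)$ is periodic along the boundary, and its surface states are Bloch waves organized in bands; see Davies--Simon \cite{DS78} for the basic theory of half-crystals. A typical cut has no translation symmetry, and the picture changes. Hempel--Kohlmann \cite{HK11} found that the gaps fill up with spectrum at a grain boundary as its angle tends to zero. Gontier \cite{Gon21} proved that, for $d=2$, an incommensurate cut fills all the gaps completely. These results locate the surface spectrum but leave its type open. Fefferman--Fliss--Weinstein \cite{FFW24}, who studied the rational edges of the honeycomb lattice, also ask what happens at irrational ones. The basic problem is thus: {\it do the surface states of an irrationally cut crystal propagate along the boundary, or are they localized?} We know of no periodic potential for which this has been decided for \eqref{model}. Localization of surface states is known for the surface Maryland model \cite{KP97,JM98}, but there an exactly solvable quasi-periodic potential is placed by hand on a coordinate hyperplane of $\Z^d$.

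We approach the problem through the theory of quasi-periodic operators with monotone potentials. This theory began with the Maryland model \cite{FP84,Sim85}. In dimension one, Jitomirskaya--Kachkovskiy \cite{JK19,JK24} proved localization for Lipschitz monotone potentials by non-perturbative methods. On $\Z^d$, Cao--Shi--Zhang \cite{CSZ24} proved localization for all phases at small hopping. Their key observation is that there is only one resonant Rellich function (parameterized eigenvalue), and that it is monotone in the phase, so the Diophantine condition keeps resonances far apart. Kachkovskiy--Parnovski--Shterenberg \cite{KPS24} independently obtained a similar theorem; see \cite{Cao26,CSW26,KPS26} for recent work on long-range hopping and spectral gaps.

The operator \eqref{model} has neither a monotone potential nor a small parameter. However, its {\it domain} is monotone in $\theta$. We show that this is enough to produce a single monotone Rellich function, and thereby solve the above problem in the first gap.

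\subsection{Main results}
\begin{thm}\label{main}
Assume {\rm({\bf G})} and $\nu\in{\rm DC}_{\tau,\gamma}$. There are an open interval $\Theta\subset\R$, a smooth bijection $\E:\Theta\to I$ with $\E'>0$, and, for each $E\in I$, a normalized eigenfunction $\psi_E$ of $H(\E^{-1}(E))$ with eigenvalue $E$, such that the following holds.
\begin{enumerate}
\item For every $\theta\in\R$, the spectrum of $H(\theta)$ in $I$ is pure point and simple. The eigenvalues and eigenfunctions are
\begin{equation}\label{list}
E_n=\E(\theta-n\cdot\nu),\qquad \psi_{E_n}(\cdot-n),\qquad n\in\Gamma,\ \ \theta-n\cdot\nu\in\Theta.
\end{equation}
In particular, the eigenvalues are dense in $I$.
\item For every compact interval $J\subset I$ there are $C,c>0$ such that
\begin{equation}\label{decay}
|\psi_E(x)|\leq Ce^{-c|x|}\qquad\text{for all }E\in J.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{dyn}
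Under the same assumptions, for every compact interval $J\subset I$ there are $C,c>0$ such that the integral kernel of $e^{itH(\theta)}\mathbf 1_J(H(\theta))$ satisfies
$$\sup_{t\in\R}\left|\left(e^{itH(\theta)}\mathbf 1_J(H(\theta))\right)(x,y)\right|\leq Ce^{-c|x-y|}$$
for all $\theta\in\R$ and $x,y\in\Omega_\theta$.
\end{thm}

\begin{rem}
Condition ({\bf G}) holds, for example, for all large multiples of a potential with one non-degenerate global minimum per cell \cite{Sim84}. The theorems are not restricted to this regime. The gap may be arbitrarily narrow, and no relation between $V$ and $\tau,\gamma$ is required.
\end{rem}

\begin{rem}
Some arithmetic condition is necessary. If $n\cdot\nu=0$ for some $n\in\Gamma\setminus\{0\}$, then $H(\theta)$ commutes with translation by $n$ and has no eigenvalue of finite multiplicity. Time-reversal symmetry is also used, in Proposition \ref{eig}. In a magnetic field, edge spectrum can be absolutely continuous \cite{FGW00}.
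\end{rem}

\begin{rem}
We make no claim about gaps that lie above two or more bands. There the scalar equation \eqref{transport} has to be replaced by a system, and the problem remains open.
\end{rem}

\subsection{Main new ingredients of the proof}
From \cite{CSZ24} we take the strategy: show that there is exactly one resonant branch, show that it is monotone, and use the resulting separation of resonances. In that paper the branch is found scale by scale, by a Schur complement and Rouch\'e's theorem, starting from the diagonal operator. Here there is no such starting point, and we count the branches directly in infinite volume.

\subsubsection{Monotonicity as a positive commutator}
A Fourier transform in the boundary variables and in $\theta$ turns the family $H(\theta)$ into a family of dual operators $A(k,E)$. This is a form of Aubry duality, and is related to the lifting used for Diophantine boundary layers in \cite{GM12}. By Rellich's identity, monotonicity in $\theta$ becomes a positive commutator estimate for $A(k,E)$. Positivity of the force exerted by a wall was used for quantum Hall edges in \cite{FGW00}. The weighted estimates that we deduce from it are in the spirit of \cite{Mou81,JMP84}.

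\subsubsection{Counting the resonant branches}
The main step is Proposition \ref{count}: {\it the space of polynomially bounded solutions of the dual equation is one-dimensional.} The quadratic form of $H_{\rm per}(k)-E$ has exactly one negative direction. We show that this direction forces a solution to exist, and that the solutions embed as a subspace on which the form vanishes. This is a version of the Morse index theorem \cite{Sma65} for a family with dense spectrum. It is close in spirit to Kellendonk's relation between boundary pressure and gap labels \cite{Kel05}. Finite-dimensional central bundles for dual long-range operators appear, in a different setting, in \cite{LWYZ26}.

\subsubsection{From rapid to exponential decay}
The solutions form a line bundle over the Brillouin zone. As in the Maryland model, a scalar cohomological equation then produces an eigenfunction. Since $V$ is only smooth, this gives decay faster than every power, but not exponential decay. To obtain \eqref{decay}, we separate the resonant sites at all scales as in \cite{CSZ24}, and use an Agmon weight \cite{Agm82} that is constant near each of them.

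\subsection{Some notation in the paper}
\begin{itemize}
\item $\Gamma^*=\{m:\ m\cdot n\in2\pi\Z\text{ for all }n\in\Gamma\}$, and $V(x)=\sum_{l\in\Gamma^*}V_le^{il\cdot x}$. The coefficients $V_l$ decay faster than every power of $|l|$.
\item $x_\pl=x-(x\cdot\nu)\nu$ and $\la x\ra=(1+|x|^2)^{1/2}$. The open ball with center $x$ and radius $r$ is $B(x,r)$.
\item $s=x\cdot\nu-\theta$ is the distance to the boundary. For a function of $s$, a prime denotes $\partial_s$, and $u'(0)$ is the trace of $\partial_su$ at $s=0$.
\item Inner products are antilinear in the first variable.
\item Constants $C,c>0$ may depend on $V,\Gamma,\nu$. They are uniform in $\theta\in\R$ and in $(k,E)$ ranging over a compact subset of $\R^d\times I$. Further dependence is shown by subscripts.
\end{itemize}

\subsection{Organization of the paper}
In \S\ref{dual} we introduce the dual operator and prove the estimates that follow from monotonicity. In \S\ref{rellich} we count the dual solutions and construct $\E$ and $\psi_E$. Theorems \ref{main} and \ref{dyn} are proved in \S\ref{loc}.

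\section{The dual operator}\label{dual}
\subsection{Definition of $A(k,E)$}
In the coordinates $(x_\pl,s)\in\nu^\perp\times\R_+$ we have
\begin{equation}\label{frame}
H(\theta)=-\Delta_{x_\pl}-\partial_s^2+V(x_\pl+(\theta+s)\nu),
\end{equation}
with the $\theta$-independent domain $H^2\cap H^1_0$. Let $\hat w$ denote the Fourier transform of $w$ in $x_\pl$. Then $(H(\theta)-E)w=0$ if and only if
\begin{equation}\label{ansatz}
W(\xi)=e^{-i\theta\,\xi\cdot\nu}\,\hat w(\xi_\pl,\cdot),\qquad\xi\in\R^d,
\end{equation}
satisfies
\begin{equation}\label{Weq}
-W''(\xi)+(|\xi_\pl|^2-E)W(\xi)+\sum_{l\in\Gamma^*}V_le^{i(l\cdot\nu)s}W(\xi-l)=0.
\end{equation}
This equation does not contain $\theta$, and it couples only points in the same coset $k+\Gamma^*$. For a sequence $u=(u_m)_{m\in\Gamma^*}$ of functions of $s$, we therefore define $A=A(k,E)$ by
$$(Au)_m=-u_m''+(|(k+m)_\pl|^2-E)u_m+(\bV u)_m,\qquad(\bV u)_m=\sum_lV_le^{i(l\cdot\nu)s}u_{m-l}.$$
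Throughout, $k\in\R^d$ and $E\in I$. Put
$$(Pu)_m=(m\cdot\nu)u_m,\qquad\bV'=\partial_s\bV=i[P,\bV].$$

Let $\X=\ell^2(\Gamma^*;L^2(\R_+))$, with norm $\|\cdot\|$. Let $\D$ consist of the sequences with $u_m\in H^2\cap H_0^1(\R_+)$ and
$$\|u\|_\D^2=\sum_m\left(\|u_m''\|^2+\la m_\pl\ra^4\|u_m\|^2\right)<\infty.$$
For $\sigma\in\R$, let $\X_\sigma$ and $\D_\sigma$ be the spaces with norms $\|u\|_\sigma=\|\la P\ra^\sigma u\|$ and $\|\la P\ra^\sigma u\|_\D$. Their unions over $\sigma$ are $\X_{-\infty}$ and $\D_{-\infty}$. We call $u\in\D$ {\it finite} if it has finitely many nonzero components. Finite sequences are dense in each $\D_\sigma$.

The diagonal operator $A-\bV$ is self-adjoint on $\D$ and commutes with $P$, while $\bV$ is symmetric and bounded on every $\X_\sigma$. Hence, if $u,f\in\X_\sigma$ and $Au=f$ holds when tested against finite sequences, then $u\in\D_\sigma$ and
\begin{equation}\label{reg}
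\|u\|_{\D_\sigma}\leq C_\sigma(\|u\|_\sigma+\|f\|_\sigma).
\end{equation}
With $(\mathcal T_lu)_m=u_{m+l}$ and $(\mathcal Cu)_m=\overline{u_{-m}}$, we have, for $t\in\R$ and $l\in\Gamma^*$,
\begin{equation}\label{sym}
\begin{gathered}
A(k+t\nu,E)=A(k,E),\qquad A(k+l,E)\mathcal T_l=\mathcal T_lA(k,E),\\
A(-k,E)\,\mathcal C=\mathcal C A(k,E).
\end{gathered}
\end{equation}

We will also use the gauge $\tilde u_m(s)=e^{-i((k+m)\cdot\nu)s}u_m(s)$, in which the coefficients do not depend on $s$:
\begin{equation}\label{shear}
\widetilde{Au}=L\tilde u-2iP_k\tilde u'-\tilde u'',\qquad L=H_{\rm per}(k)-E,\quad P_k=P+k\cdot\nu.
\end{equation}
Here $L$ acts on Fourier coefficients, in $\ell^2(\Gamma^*)$. By ({\bf G}), {\it $L$ is invertible and has exactly one negative eigenvalue}, counted with multiplicity.

\subsection{Monotonicity in the phase}
\begin{lem}\label{mono}
For $u\in\D$ we have
\begin{align}
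\la u,\bV'u\ra&=\|u'(0)\|^2-2\re\la u',Au\ra,\label{R1}\\
\|u\|_\D&\leq C(\|Au\|+\|u'(0)\|),\label{R2}\\
\la u,\bV'u\ra&\geq c\|u\|^2-C\|Au\|^2.\label{R3}
\end{align}
The same holds with $A$, $\bV'$, $\D$ replaced by $H(\theta)-E$, $\nu\cdot\nabla V$, $H^2\cap H^1_0$.
\end{lem}
\begin{proof}
Since $u(0)=0$, integration by parts gives
$$2\re\la u',-u''\ra=\|u'(0)\|^2,\qquad2\re\la u',\bV u\ra=-\la u,\bV'u\ra.$$
The remaining term of $A$ contributes nothing to $\re\la u',Au\ra$. This proves \eqref{R1}.

Let $A^\R$ be the operator given by the same expression for $s\in\R$. By \eqref{shear} and a Fourier transform in $s$, it is unitarily equivalent to the direct integral over $t\in\R$ of
$$L+2tP_k+t^2=H_{\rm per}(k+t\nu)-E.$$
By ({\bf G}), it has a bounded inverse. Extend $u$ by zero and put $g=(A^\R)^{-1}u$. Then $\|g\|+\|g''\|\leq C\|u\|$, so $\|g(0)\|\leq C\|u\|$. Green's formula gives
$$\|u\|^2=\la A^\R g,u\ra=\la g,Au\ra-\la g(0),u'(0)\ra\leq C\|u\|(\|Au\|+\|u'(0)\|).$$
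Together with \eqref{reg}, this proves \eqref{R2}.

By \eqref{R2} we have $\|u'(0)\|^2\geq c\|u\|^2-\|Au\|^2$, and by \eqref{reg} we have $\|u'\|\leq C(\|u\|+\|Au\|)$. Inserting these bounds in \eqref{R1} gives \eqref{R3}.

For $H(\theta)-E$, repeat the proof with $A^\R$ replaced by $-\Delta+V-E$ on $L^2(\R^d)$.
\end{proof}

\subsection{Weighted estimates}
For a function $h$ on $\R$ we write $hu$ for $h(P)u$.

\begin{lem}\label{weight}
Let $\sigma\in\R$, $R\geq1$ and $h(p)=\la p/R\ra^\sigma$. Then
\begin{equation}\label{comm}
\|[\bV,h]u\|\leq C_\sigma R^{-1}\|hu\|,\qquad u\in\X_\sigma.
\end{equation}
There is $R_\sigma$ such that for $R\geq R_\sigma$, every real primitive $F$ of $h^2$ and every finite $u$,
\begin{equation}\label{flux}
\|hu\|^2\leq C\left(|\la Fu,Au\ra|+\|hAu\|^2\right).
\end{equation}
\end{lem}
\begin{proof}
We have $|\frac{dh}{dp}|\leq|\sigma|h/R$ and $h(p+t)\leq C_\sigma\la t\ra^{|\sigma|}h(p)$. Hence, for some $M=M(\sigma)$,
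\begin{align*}
|h(p+t)-h(p)|&\leq C_\sigma R^{-1}\la t\ra^Mh(p),\\
|F(p+t)-F(p)-t\,h(p)h(p+t)|&\leq C_\sigma R^{-1}\la t\ra^Mh(p)h(p+t).
\end{align*}
The $l$-th term of $\bV$ shifts $P$ by $t=l\cdot\nu$, and $\sum_l|V_l|\la l\ra^M<\infty$. So the first bound gives \eqref{comm}, and the second gives
$$|\la u,i[F,\bV]u\ra-\la hu,\bV'hu\ra|\leq C_\sigma R^{-1}\|hu\|^2.$$
Since $[F,\bV]=[F,A]$, we have $|\la u,i[F,\bV]u\ra|\leq2|\la Fu,Au\ra|$. On the other hand, \eqref{R3} and \eqref{comm} give
$$\la hu,\bV'hu\ra\geq(c-C_\sigma R^{-2})\|hu\|^2-C\|hAu\|^2.$$
For large $R$, \eqref{flux} follows.
\end{proof}

\begin{prop}\label{solve}
Let $\sigma\geq0$.
\begin{enumerate}
\item For $u\in\D_{\sigma+1}$ we have $\|u\|_{\D_\sigma}\leq C_\sigma\|Au\|_{\sigma+1}$.
\item For $f\in\X_{-\sigma}$ there is $v$ with $Av=f$ and $\|v\|_{\D_{-\sigma-1}}\leq C_\sigma\|f\|_{-\sigma}$.
\end{enumerate}
\end{prop}
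\begin{proof}
Take $R=R_\sigma$ and $F(0)=0$ in Lemma \ref{weight}. Then $|F(p)|\leq|p|h(p)^2$, so $|\la Fu,Au\ra|\leq\|hu\|\,\|PhAu\|$. Now \eqref{flux} and \eqref{reg} prove (1) for finite $u$, and density proves it in general.

By (1), the functional $Au\mapsto\la f,u\ra$ is well defined on $A\D_{\sigma+1}\subset\X_{\sigma+1}$ and has norm at most $C_\sigma\|f\|_{-\sigma}$. It is therefore represented by some $v\in\X_{-\sigma-1}$ with the same bound. Thus $Av=f$ weakly, and \eqref{reg} gives (2).
\end{proof}

Next we show that a polynomially bounded solution is bounded on average in $m\cdot\nu$ and decays exponentially in $s$.

\begin{prop}\label{growth}
Let $\sigma\geq0$, $u\in\D_{-\sigma}$ and $Au=0$. Put $h_R(p)=\la p/R\ra^{-\sigma-2}$. Then $e^{cs}u\in\D_{-\sigma}$ and, for all large $R$,
\begin{equation}\label{gr}
\|e^{cs}h_Ru\|_\D\leq C\|h_Ru'(0)\|\leq C_uR^{1/2}.
\end{equation}
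In particular, $u\in\D_{-1}$, and $u'(0)=0$ implies $u=0$.
\end{prop}
\begin{proof}
Let $u_+=\mathbf 1_{P\geq0}u$ and $f=Au_+=[\bV,\mathbf 1_{P\geq0}]u$. The $l$-th term of this commutator only connects components with $|m\cdot\nu|\leq|l|$. Hence $f$ belongs to every $\X_{\sigma'}$. Take $F(p)=-\int_p^\infty h_R^2$, so that
$$|F(p)|\leq C_\sigma R\la p/R\ra^{-2\sigma-3}\qquad\text{for }p\geq0.$$
Both sides of \eqref{flux} are then continuous in the norm of $\D_{-\sigma}$ on sequences supported in $\{P\geq0\}$. Thus \eqref{flux} applies to $u_+$ and gives
$$\|h_Ru_+\|^2\leq C_\sigma\left(R\|u\|_{-\sigma}\|f\|_\sigma+\|f\|^2\right)\leq C_uR.$$
The same argument with $F(p)=\int_{-\infty}^ph_R^2$ applies to $u-u_+$. Since $Ah_Ru=[\bV,h_R]u$, \eqref{reg} and \eqref{comm} yield $\|h_Ru\|_\D\leq C_uR^{1/2}$. Taking the trace proves the second inequality in \eqref{gr}.

For $j\geq1$ put $v=e^{cj\tanh(s/j)}h_Ru\in\D$. By \eqref{comm},
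$$\|Av\|\leq(Cc+C_\sigma R^{-1})\|v\|_\D,\qquad v'(0)=h_Ru'(0).$$
For small $c$ and large $R$, \eqref{R2} gives $\|v\|_\D\leq C\|h_Ru'(0)\|$. Letting $j\to\infty$ proves the first inequality in \eqref{gr}. The same argument with $\la p/R\ra^{-\sigma}$ in place of $h_R$ shows that $e^{cs}u\in\D_{-\sigma}$.

Finally, \eqref{gr} gives $\|\mathbf 1_{|P|\leq R}u\|_\D^2\leq C_uR$. Summation over dyadic shells shows that $u\in\D_{-1}$.
\end{proof}

\section{Construction of the Rellich function}\label{rellich}
\subsection{Existence and uniqueness of the resonant branch}
Define
$$\N(k,E)=\{u\in\D_{-\infty}:\ A(k,E)u=0\}.$$

\begin{prop}\label{count}
For every $k\in\R^d$ and $E\in I$ we have $\dim\N(k,E)=1$.
\end{prop}
\begin{proof}
Note first that $u\in\D_2$ implies
$$\sum_m\left(\|\tilde u_m''\|^2+\la m\ra^2\|\tilde u_m'\|^2+\la m\ra^4\|\tilde u_m\|^2\right)<\infty.$$
This justifies the integrations by parts below. Inner products under an integral sign are taken in $\ell^2(\Gamma^*)$.

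\smallskip
\noindent{\bf Step 1: $\N\neq\{0\}$.} Suppose that $\N=\{0\}$. By \eqref{reg}, an element of $\X_{-3}$ that annihilates $A\D_3$ belongs to $\N$. So $A\D_3$ is dense in $\X_3$. By Proposition \ref{solve}(1), the equation $Au=f$ then has a solution $u\in\D_2$ for every $f\in\X_3$.

Since $L$ has a negative eigenvalue, there is a finitely supported $b\in\ell^2(\Gamma^*)$ with $\la b,Lb\ra<0$. Let $\chi\in C_c^\infty([0,\infty))$ satisfy $\chi(0)=1$. Applying the differential expression $A$ to $\chi(s)b$ gives some $f\in\X_3$. Solve $Au=f$ with $u\in\D_2$, and put $v=\chi b-u$. Then $Av=0$ and $\tilde v(0)=b$. By \eqref{shear},
$$0=2\re\int_0^\infty\la\tilde v',\,L\tilde v-2iP_k\tilde v'-\tilde v''\ra\,ds=-\la b,Lb\ra+\|\tilde v'(0)\|^2>0,$$
where we used that $\la\tilde v',P_k\tilde v'\ra$ is real. This is a contradiction.

\smallskip
\noindent{\bf Step 2: $\dim\N\leq1$.} Let $u\in\N$. We use Proposition \ref{growth} with $\sigma=1$. Integrating by parts against the oscillating factor in $\tilde u_m$, we obtain
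$$\sup_{0\leq t\leq\infty}\left|\int_0^t\tilde u_m\,ds\right|\leq C\la m\cdot\nu\ra^{-1}\|e^{cs}u_m\|_{H^1}=:\beta_m.$$
By \eqref{gr}, $\sum_{|m\cdot\nu|\leq R}\|e^{cs}u_m\|_{H^1}^2\leq C_uR$ for large $R$. Hence $\beta\in\ell^2(\Gamma^*)$, and
$$z:=\int_0^\infty\tilde u\,ds\in\ell^2(\Gamma^*),$$
the integral being taken componentwise. The vector $z$ depends linearly on $u$. Integrating each component of \eqref{shear} over $\R_+$ gives
\begin{equation}\label{Lz}
(Lz)_m=-u_m'(0),\qquad m\in\Gamma^*.
\end{equation}

We claim that
\begin{equation}\label{iso}
\lim_{R\to\infty}\la h_Rz,Lh_Rz\ra=0.
\end{equation}
Put $v=h_R\tilde u$ and $y(s)=\int_0^sv$. We have $e^{cs}h_Ru\in\D_2$, $v(0)=y(0)=0$ and $y(\infty)=h_Rz$. Therefore
\begin{align*}
2\re\int_0^\infty\la y,Lv\ra\,ds&=\la h_Rz,Lh_Rz\ra,\\
\re\int_0^\infty\la y,-2iP_kv'\ra\,ds&=\re\int_0^\infty\la v,2iP_kv\ra\,ds=0,\\
\re\int_0^\infty\la y,-v''\ra\,ds&=\re\int_0^\infty\la v,v'\ra\,ds=0.
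\end{align*}
Now use \eqref{shear}, the bound $\|y(s)\|\leq\|\beta\|$, and $Ah_Ru=[\bV,h_R]u$. With \eqref{comm} and \eqref{gr}, these give
\begin{align*}
|\la h_Rz,Lh_Rz\ra|&\leq2\|\beta\|\int_0^\infty\|([\bV,h_R]u)(s)\|\,ds\\
&\leq C\|\beta\|R^{-1}\|e^{cs}h_Ru\|\leq C_uR^{-1/2}.
\end{align*}
This proves \eqref{iso}.

Let $b_0$ be the normalized eigenvector of $L$ with negative eigenvalue. All other eigenvalues of $L$ are positive, so
$$\la h_Rz,Lh_Rz\ra\geq c\|h_Rz\|^2-C|\la b_0,h_Rz\ra|^2.$$
Since $h_Rz\to z$ in $\ell^2$, \eqref{iso} gives $\|z\|\leq C|\la b_0,z\ra|$. Thus $\la b_0,z\ra=0$ implies $z=0$. Then $u'(0)=0$ by \eqref{Lz}, and $u=0$ by Proposition \ref{growth}. So the linear functional $u\mapsto\la b_0,z\ra$ is injective on $\N$.
\end{proof}

\subsection{Smooth dependence on $k$ and $E$}
Write $\lambda=(k,E)$. We call a function with values in $\D_{-\infty}$ {\it smooth} if, for every $j$, it is locally of class $C^j$ with values in some $\D_{-\sigma}$.

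Fix $\lambda_0$ and a nonzero $u^0\in\N(\lambda_0)$. Choose a functional $\ell(u)=\la\chi,u_{m_0}\ra$, with $m_0\in\Gamma^*$ and $\chi\in L^2(\R_+)$, such that $\ell(u^0)=1$.

\begin{lem}\label{smooth}
For $\lambda$ in a neighborhood of $\lambda_0$, the map
$$\mathcal A(\lambda):\D_{-\infty}\to\X_{-\infty}\oplus\C,\qquad\mathcal A(\lambda)u=(A(\lambda)u,\ell(u)),$$
is bijective. For every $j\geq0$ and $\sigma\geq1$ there is $\sigma'$ such that its inverse $\mathcal R(\lambda)$ is of class $C^j$ as a bounded operator from $\X_{-\sigma}\oplus\C$ to $\D_{-\sigma'}$.
\end{lem}
\begin{proof}
For each $\sigma$, $A(\lambda)$ is a polynomial in $\lambda$ whose coefficients are bounded from $\D_\sigma$ to $\X_\sigma$. Since $u^0\in\D_{-1}$, it follows that $\|A(\lambda)u^0\|_{-1}\leq C|\lambda-\lambda_0|$. By Proposition \ref{solve}(2), $\N(\lambda)$ contains an element within $C|\lambda-\lambda_0|$ of $u^0$ in $\D_{-2}$. By Proposition \ref{count}, for $\lambda$ near $\lambda_0$ the space $\N(\lambda)$ is thus spanned by a vector $u^\lambda$ with $\ell(u^\lambda)=1$, bounded in $\D_{-2}$.

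Hence $\mathcal A(\lambda)$ is injective. Its inverse is $\mathcal R(\lambda)(f,t)=v+(t-\ell(v))u^\lambda$, with $v$ from Proposition \ref{solve}(2). For $\sigma\geq1$, this operator is bounded from $\X_{-\sigma}\oplus\C$ to $\D_{-\sigma-1}$, uniformly near $\lambda_0$. Finally,
$$\mathcal R(\lambda)-\mathcal R(\lambda')=\mathcal R(\lambda)\left(\mathcal A(\lambda')-\mathcal A(\lambda)\right)\mathcal R(\lambda').$$
This gives continuity of $\mathcal R$, then the formula $\partial\mathcal R=-\mathcal R(\partial\mathcal A)\mathcal R$, and then all higher derivatives by induction. Each factor $\mathcal R$ costs one power of $\la P\ra$.
\end{proof}

\subsection{Construction of $\psi_E$}
\begin{prop}\label{eig}
There are a smooth function $\vartheta:I\to\R$ and normalized functions $\psi_E$ with $H(\vartheta(E))\psi_E=E\psi_E$. In the coordinates \eqref{frame}, the map $E\mapsto\psi_E\in L^2$ is continuous. For every compact $J\subset I$ and every $N$,
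\begin{equation}\label{rapid}
\sup_{E\in J}\|\la x\ra^N\psi_E\|<\infty.
\end{equation}
\end{prop}
\begin{proof}
Identify $\N(k,E)$ with $\N(k+l,E)$ by $\mathcal T_l$, as allowed by \eqref{sym}. This defines a complex line bundle $\N$ over $(\R^d/\Gamma^*)\times I$. By Lemma \ref{smooth}, the local sections $\mathcal R(\lambda)(0,1)$ are smooth. So are the transition functions, which are obtained by applying the functional $\ell$ of one chart to the section of another.

By \eqref{sym}, the pull-back of $\N$ under $(k,E)\mapsto(-k,E)$ is isomorphic to the conjugate bundle $\overline{\N}$. This involution acts trivially on the second integral cohomology group, which has no torsion. Hence $c_1(\N)=-c_1(\N)=0$, and $\N$ is trivial. (This is the standard argument for Bloch bundles; see \cite{Pan07}.) So there is a smooth function $u(k,E)$ with
\begin{equation}\label{section}
0\neq u(k,E)\in\N(k,E),\qquad u(k+l,E)=\mathcal T_lu(k,E).
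\end{equation}

Since $A$ is constant in the direction $\nu$, the derivative $\nu\cdot\nabla_ku$ also lies in $\N(k,E)$. By Proposition \ref{count},
\begin{equation}\label{transport}
\nu\cdot\nabla_ku=\alpha(k,E)\,u,\qquad\alpha(k,E)=\sum_{n\in\Gamma}\alpha_n(E)e^{in\cdot k},
\end{equation}
where $\alpha$ is a smooth scalar function, periodic in $k$. By \eqref{DC}, the function
$$g(k,E)=\sum_{n\neq0}\frac{\alpha_n(E)}{i\,n\cdot\nu}\,e^{in\cdot k}$$
is smooth. Replace $u$ by $e^{-g}u$ and put $\vartheta(E)=i\alpha_0(E)$. Then \eqref{section} still holds, and
\begin{equation}\label{flat}
\nu\cdot\nabla_ku=-i\vartheta(E)\,u.
\end{equation}

Let $W(\xi)=u_0(\xi,E)$. By \eqref{section}, $u_m(k,E)=W(k+m)$, so $W$ is a nonzero solution of \eqref{Weq}. By \eqref{flat},
\begin{equation}\label{Wform}
W(\xi)=e^{-i\vartheta(E)\,\xi\cdot\nu}\varphi_E(\xi_\pl)
\end{equation}
for a function $\varphi_E:\nu^\perp\to H^2\cap H^1_0(\R_+)$. Integrate the squared norms of the $k$-derivatives of $u$ over a period cell of $\Gamma^*$. We find that for every multi-index $\mathbf j$ there is $\sigma$ with
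$$\sup_{E\in J}\int_{\R^d}\la\xi\cdot\nu\ra^{-2\sigma}\left(\|\partial_\xi^{\mathbf j}W''\|^2+\la\xi_\pl\ra^4\|\partial_\xi^{\mathbf j}W\|^2\right)d\xi<\infty.$$
For $\mathbf j=0$, this excludes exponential growth in \eqref{Wform}. Hence $\vartheta(E)$ is real.

Define $w_E$ by $\hat w_E=\varphi_E$. By Plancherel's theorem, $\la x_\pl\ra^Nw_E$ is bounded in $H^2\cap H_0^1$ for $E\in J$ and each $N$. By \eqref{ansatz}, $(H(\vartheta(E))-E)w_E=0$. Restricting \eqref{Wform} to $|\xi\cdot\nu|\leq1$ shows that $E\mapsto w_E\in L^2$ is continuous. Applying \eqref{R2} to $e^{cj\tanh(s/j)}w_E$, as in the proof of Proposition \ref{growth}, gives $\|e^{cs}w_E\|\leq C\|w_E'(0)\|\leq C$. Thus $\psi_E=w_E/\|w_E\|$ has all the stated properties.
\end{proof}

\subsection{Verification of the Lipschitz monotonicity property}
\begin{prop}\label{lip}
The function $\vartheta$ has positive derivative on $I$. Its inverse $\E$, defined on $\Theta=\vartheta(I)$, satisfies
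$$\E'(\theta)=\int_{\partial\Omega_\theta}|\partial_\nu\psi_{\E(\theta)}|^2>0.$$
In particular, for every compact interval $J\subset I$,
\begin{equation}\label{LC}
\E(\theta_2)-\E(\theta_1)\geq c_J(\theta_2-\theta_1),\qquad\theta_1\leq\theta_2,\quad\theta_1,\theta_2\in\vartheta(J).
\end{equation}
\end{prop}
\begin{proof}
In the coordinates \eqref{frame},
$$(\tilde E-E)\la\psi_E,\psi_{\tilde E}\ra=\la\psi_E,(H(\vartheta(\tilde E))-H(\vartheta(E)))\psi_{\tilde E}\ra.$$
Divide by $\tilde E-E$, let $\tilde E\to E$, and use \eqref{R1}. This gives
$$1=\frac{d\vartheta}{dE}\,\la\psi_E,(\nu\cdot\nabla V)\psi_E\ra=\frac{d\vartheta}{dE}\,\|\psi_E'(0)\|^2,$$
and the assertions follow.
\end{proof}

\section{Localization}\label{loc}
Translation by $n\in\Gamma$ carries $H(\theta-n\cdot\nu)$ to $H(\theta)$. Hence \eqref{list} consists of eigenvalues and eigenfunctions of $H(\theta)$. These eigenvalues are distinct by \eqref{DC} and Proposition \ref{lip}. They are dense in $I$ because $\Gamma\cdot\nu$ is dense in $\R$. It remains to prove that the list is complete and that the decay is exponential.

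\subsection{Pure point spectrum}
By a {\it generalized eigenfunction} we mean a nonzero $w\in H^2_{\rm loc}(\overline{\Omega_\theta})$ which vanishes on the boundary, solves $(-\Delta+V-E)w=0$, and satisfies $\la x\ra^{-N}w\in L^2$ for some integer $N$. We use Schnol's theorem in the following form: the spectral measures of $H(\theta)$ are carried by the set of $E$ for which a generalized eigenfunction exists. This follows from the eigenfunction expansion for bounded potentials on $\R^d$ \cite[\S C.5]{Sim82}. Indeed, $H(\theta)$ is the restriction to odd functions of the operator whose potential is the even reflection of $V$ across $\partial\Omega_\theta$.

The next proposition shows that the part of this set lying in $I$ is the countable set of eigenvalues \eqref{list}, and that each of them is simple. It therefore proves Theorem \ref{main}(1).

\begin{prop}\label{unique}
Let $\theta\in\R$ and $E\in I$, and let $w$ be a generalized eigenfunction of $H(\theta)$ with energy $E$. Then there is a unique $n\in\Gamma$ with $\theta=\vartheta(E)+n\cdot\nu$, and $w$ is a multiple of $\psi_E(\cdot-n)$.
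\end{prop}
\begin{proof}
By local elliptic estimates, $\la x\ra^{-N}w\in H^2$. For $R'\geq R\geq1$ put $\rho=\la x_\pl/R\ra^{-N}\la s/R'\ra^{-N}$. Then
$$\|(H(\theta)-E)\rho w\|\leq C_NR^{-1}\|\rho w\|_{H^1}.$$
Fix a large $R$, apply \eqref{R2} to $\rho w$, and let $R'\to\infty$. We obtain $\la x_\pl\ra^{-N}w\in H^2\cap H_0^1$.

Define the distribution $Z(\xi)=e^{-i\theta\,\xi\cdot\nu}\hat w(\xi_\pl,\cdot)$, and put $v(k)=(Z(k+m))_{m\in\Gamma^*}$. By the bound just proved,
$$G:=\la\xi\cdot\nu\ra^{-1}(-\partial_s^2+\la\xi_\pl\ra^2)Z\in H^{-N}(\R^d;L^2(\R_+)).$$
Write $G$ as a sum of derivatives of order at most $N$ of $L^2$ functions. This shows that $\sum_m\|\chi\,G(\cdot+m)\|^2_{H^{-N}}<\infty$ for every $\chi\in C_c^\infty(\R^d)$. Therefore
$$v\in H^{-N}_{\rm loc}(\R^d;\D_{-1}).$$
By \eqref{Weq} and the definition of $Z$, we have, as distributions in $k$,
$$A(k,E)v=0,\qquad v(\cdot+l)=\mathcal T_lv,\qquad\nu\cdot\nabla_kv=-i\theta v.$$

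A distribution of this kind can be multiplied by operator-valued functions of class $C^N$. So Lemma \ref{smooth} gives, locally in $k$,
$$v=\mathcal R\mathcal Av=\ell(v)\,\mathcal R(0,1).$$
Thus $v=a\,u(\cdot,E)$, where $u$ is the section satisfying \eqref{section} and \eqref{flat}, and $a$ is a nonzero $\Gamma^*$-periodic scalar distribution. Comparing the derivatives along $\nu$, we get
$$\nu\cdot\nabla a=-i(\theta-\vartheta(E))\,a.$$
If $a=\sum_{n\in\Gamma}a_ne^{-in\cdot k}$, this says that $a_n(\theta-\vartheta(E)-n\cdot\nu)=0$ for all $n$. The numbers $n\cdot\nu$ are distinct, so exactly one $a_n$ is nonzero. By \eqref{Wform}, $\hat w=a_ne^{-in_\pl\cdot\xi_\pl}\varphi_E$. In the original coordinates, this means that $w$ is a multiple of $\psi_E(\cdot-n)$.
\end{proof}

\subsection{Anderson localization}
We now prove Theorem \ref{main}(2). Fix a compact interval $J\subset I$ and $E\in J$. Put $\theta=\vartheta(E)$, $H=H(\theta)$, and write $\psi^{(n)}=\psi_{E_n}(\cdot-n)$ for the eigenfunctions \eqref{list}. Thus $E_0=E$ and $\psi^{(0)}=\psi_E$. All constants below are independent of $E\in J$.

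Let $r_1$ be a large constant. For $j\geq1$ define
$$r_{j+1}=r_j^2,\qquad\delta_j=r_j^{-4\tau},$$
and let the set of $j$-resonant sites be
$$S_j=\{n\in\Gamma\setminus\{0\}:\ \theta-n\cdot\nu\in\Theta,\ \ |E_n-E|\leq\delta_j\}.$$
For large $r_1$, these energies lie in a fixed compact subinterval of $I$. Since $E_n\neq E$ for $n\neq0$, each site belongs to only finitely many $S_j$. For distinct $n,n'\in S_j\cup\{0\}$, \eqref{DC} and \eqref{LC} give
$$\gamma|n-n'|^{-\tau}\leq|(n-n')\cdot\nu|\leq C\delta_j.$$
Hence, if $r_1$ is large enough,
\begin{equation}\label{sep}
|n-n'|\geq r_j^3.
\end{equation}
Let $\mathcal B=\bigcup_{j\geq1}\bigcup_{n\in S_j}B(n,r_j)$.

\begin{lem}\label{green}
If $u$ is in the domain of $H$ and $f=(H-E)u$ vanishes on $\mathcal B\cap\Omega_\theta$, then
$$\|u-\la\psi_E,u\ra\psi_E\|\leq C\|f\|.$$
\end{lem}
\begin{proof}
By \eqref{rapid} and the Cauchy--Schwarz inequality, for $2N>d$,
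$$\sum_{n\in S_j}|\la\psi^{(n)},f\ra|^2\leq C_N\sum_{n\in S_j}\int_{|x-n|\geq r_j}\frac{|f(x)|^2}{\la x-n\ra^{2N}}\,dx\leq C_Nr_j^{d-2N}\|f\|^2.$$
By Theorem \ref{main}(1) and the spectral theorem,
$$\|u-\la\psi_E,u\ra\psi_E\|^2\leq\delta_1^{-2}\|f\|^2+\sum_{j\geq1}\delta_{j+1}^{-2}\sum_{n\in S_j\setminus S_{j+1}}|\la\psi^{(n)},f\ra|^2.$$
Since $\delta_{j+1}^{-2}=r_j^{16\tau}$, it suffices to take $2N\geq d+16\tau+1$.
\end{proof}

\begin{lem}\label{agmon}
For every $M>0$ there is a bounded smooth function $\phi$ on $\R^d$ such that $\nabla\phi=0$ on $\mathcal B$,
$$\min(|x|/2,M)-2\leq\phi(x)\leq2|x|+2,\qquad|\nabla\phi|+|\Delta\phi|\leq C,$$
where $C$ is independent of $M$.
\end{lem}
\begin{proof}
By \eqref{sep}, the balls $B(n,r_j^2)$, $n\in S_j$, are disjoint and lie in $\{|x|\geq r_j^3/2\}$. Define $\Phi_j:\R^d\to\R^d$ to be the identity outside these balls. Inside them, put
$$\Phi_j(n+te)=n+\frac{\max(t-2r_j,0)}{1-2/r_j}\,e,\qquad|e|=1,\quad0\leq t\leq r_j^2.$$
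The map $\Phi_j$ sends $B(n,2r_j)$ to $n$ and has Lipschitz constant at most $(1-2/r_j)^{-1}$. Moreover,
$$|\Phi_j(x)-x|\leq\min(2r_j,\ 4r_j^{-2}|x|).$$
On each bounded set, the compositions $\Phi_j\circ\cdots\circ\Phi_1$ are eventually independent of $j$. For large $r_1$, their limit $\Phi$ is $2$-Lipschitz and satisfies $|x|/2\leq|\Phi(x)|\leq2|x|$.

For $n\in S_j$, the map $\Phi$ is constant on $B(n,r_j+1)$. Indeed, $\Phi_{j-1}\circ\cdots\circ\Phi_1$ moves points by at most $\sum_{i<j}2r_i\leq r_j/2$, so it takes this ball into $B(n,2r_j)$. Now let $\phi$ be the convolution of $\min(|\Phi|,M)$ with a fixed smooth probability density supported in $B(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(2)}]
Let $0<\kappa\leq1$ and $u=e^{\kappa\phi}\psi_E$. Then
$$f:=(H-E)u=-2\kappa\nabla\phi\cdot\nabla u+(\kappa^2|\nabla\phi|^2-\kappa\Delta\phi)u$$
vanishes on $\mathcal B\cap\Omega_\theta$, and
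$$\|f\|\leq C\kappa\|u\|_{H^1}\leq C\kappa(\|u\|+\|f\|).$$
Fix $\kappa$ small, independently of $M$. Lemma \ref{green} then gives $\|u-\la\psi_E,u\ra\psi_E\|\leq\frac12\|u\|$, so that
$$\|u\|\leq2|\la\psi_E,u\ra|.$$
By \eqref{rapid}, there is $r$ with $\|\mathbf 1_{|x|>r}\psi_E\|\leq\frac14$ for all $E\in J$. Splitting the inner product at $|x|=r$, we obtain
$$|\la\psi_E,u\ra|\leq e^{\kappa(2r+2)}+\tfrac14\|u\|.$$
Hence $\|u\|\leq4e^{\kappa(2r+2)}$. Letting $M\to\infty$ gives $\|e^{\kappa|x|/2}\psi_E\|\leq C$. The local elliptic estimate
$$|\psi_E(x)|\leq C\|\psi_E\|_{L^2(B(x,1)\cap\Omega_\theta)},$$
valid up to the Dirichlet boundary, now yields \eqref{decay}.
\end{proof}

\subsection{Exponential dynamical localization}
Fix $\theta\in\R$. By Theorem \ref{main}(1), the kernel of $e^{itH(\theta)}\mathbf 1_J(H(\theta))$ is
$$\sum_{n:\,E_n\in J}e^{itE_n}\,\psi_{E_n}(x-n)\,\overline{\psi_{E_n}(y-n)}.$$
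Each $n\in\Gamma$ occurs at most once. By \eqref{decay}, the modulus of this sum is at most
$$C^2\sum_{n\in\Gamma}e^{-c|x-n|-c|y-n|}\leq C^2e^{-c|x-y|/2}\sum_{n\in\Gamma}e^{-c|x-n|/2}\leq C'e^{-c|x-y|/2},$$
with constants independent of $t$ and $\theta$. This proves Theorem \ref{dyn}.\qed

\end{document}
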